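\documentclass[a4paper,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\renewcommand\epsilon\varepsilon
\newcommand\bbR{\mathbb{R}}
\newcommand\bbZ{\mathbb{Z}}
\newcommand\bbE{\mathbb{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cE{\mathcal{E}}
\newcommand\cK{\mathcal{K}}
\newcommand\apschur{\mathrm{AP}_{p,\mathrm{cb}}^{\mathrm{Schur}}}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\re{Re}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\numberwithin{equation}{section}

\title[Schur multiplier approximation for $\Sp(2,\bbR)$]{Approximation by Schur multipliers for $\Sp(2,\bbR)$ and its universal covering group}
\author{Claude}
\date{Autonomous unpublished manuscript}

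\begin{document}

\begin{abstract}
We prove that $\Sp(2,\bbR)$, its universal covering group and their lattices have the property of completely bounded approximation by Schur multipliers on $S^p$ for $\frac32<p<3$. Haagerup and de Laat showed that these groups fail the Approximation Property, and that they fail the $S^p$-property when $p$ is far from $2$. Our result gives a converse for an explicit interval of exponents. The main ingredient is an estimate for the matrix-valued wave equation in the plane which, after averaging over time scales, loses only a small power of an iterated logarithm.
\end{abstract}

\maketitle

\section{Introduction}
Haagerup and de Laat proved in \cite{HdL2} that the universal covering group $\widetilde{\Sp}(2,\bbR)$ of $\Sp(2,\bbR)\subset\SL(4,\bbR)$ fails the Approximation Property (AP). After the work on $\SL(3,\bbR)$ in \cite{LdlS} and on $\Sp(2,\bbR)$ in \cite{HdL1}, this was the last step in showing that no connected simple Lie group of real rank at least two has the AP. The goal of this article is to find out how much approximation survives in $\widetilde{\Sp}(2,\bbR)$.

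A scale for measuring this was introduced by Lafforgue and de la Salle \cite{LdlS}. For $1\le p\le\infty$, they defined the property of completely bounded approximation by Schur multipliers on the Schatten class $S^p$, written $\apschur$. It is weak amenability for $p=\infty$, it becomes weaker as $p$ approaches $2$, and it always holds for $p=2$. For a discrete group $\Gamma$ and $1<p<\infty$, it follows from the AP, and also from the operator space approximation property of $L^p(L(\Gamma))$.

The strong form of the theorem of Haagerup and de Laat \cite[Theorem 4.1]{HdL2} says that $\widetilde{\Sp}(2,\bbR)$ fails the $\apschur$ for $p\notin[\frac{12}{11},12]$; for $\Sp(2,\bbR)$ this is due to de Laat \cite{dL}. The number $12$ was later lowered to $10$ in \cite{dLdlS}. The question of how far this range extends was left open in \cite{HdL2}. Recently, Lai and Liu \cite{LL1} proved that $\SL(3,\bbR)$ has the $\apschur$ exactly for $\frac43\le p\le4$. Their proof rests on the geometry of points and lines, and they asked about the other groups of real rank two. To our knowledge, no exponent $p\neq2$ was known for which $\Sp(2,\bbR)$ or its universal covering group has the $\apschur$. Our main result is the following.

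\begin{mainthm}
Let $G$ be a connected Lie group locally isomorphic to $\Sp(2,\bbR)$, for example $\widetilde{\Sp}(2,\bbR)$. For $\frac32<p<3$, the group $G$ and all its lattices have the $\apschur$.
\end{mainthm}

Thus the theorem of Haagerup and de Laat does not extend to all $p\ne2$, and for $\frac32<p<3$ none of the three groups on which their classification rests is an obstruction. A conjecture of Parcet \cite{Parcet} predicts that the critical exponent in real rank two is $4$. We prove that it is at least $3$ for these groups, and we do not reach the conjectured value.

From \cite{LL1} we take the idea of using logarithmically slow cutoffs of matrix entries and of localizing them to blocks. The analytic problem is different, however. For $\SL(3,\bbR)$ one meets multipliers that are singular along a parabola, whereas here the singular set is the light cone in $\bbR^3$, including its vertex. Cone multipliers are governed by local smoothing for the wave equation \cite{MSS}, which was proved in the plane by Guth, Wang and Zhang \cite{GWZ}; for operator-valued functions, see \cite{LL2}. An estimate that loses an arbitrarily small power of the time scale $T$ is too weak for our purpose, in line with the results of de la Salle \cite{dlS}. We prove an averaged estimate with loss $(\log\log T)^{1/6}$. To do so, we truncate the singular values of a wave at each angular scale. The resulting loss in the $S^3$-norm is paid for by the decrease of a square function. This is related to the pruning of wave packets by Guth, Maldague and Wang \cite{GMW}. The remaining loss is removed by a second averaging on the group.

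Section \ref{sec:prelim} contains preliminaries. In Section \ref{sec:adjoint}, we treat the adjoint group, assuming the wave estimate, which is proved in Section \ref{sec:wave}. In Section \ref{sec:main}, we pass to covering groups and lattices.

\section{Preliminaries}\label{sec:prelim}
We write $A\lesssim B$ for $A\le CB$. Constants never depend on the sizes of the matrices or on scale parameters. We put $|Z|=(Z^*Z)^{1/2}$, and we fix a smooth radial function $\gamma$, on $\bbR^2$ or $\bbR^3$, with $\gamma(\xi)=1$ for $|\xi|\le\frac12$ and $\gamma(\xi)=0$ for $|\xi|\ge1$.

\subsection{Schur multipliers on Schatten classes}
For a function $m$ on a product of two sets, let $\|m\|_{M^p}$ be the supremum of the norms of $X\mapsto mX=(m(x_a,y_b)X_{ab})$ on $S^p$, over all finite families $(x_a)$ and $(y_b)$. Repetitions are allowed, so this is a completely bounded norm. It is submultiplicative, it obeys the Riesz--Thorin theorem, and $\sup|m|=\|m\|_{M^2}\le\|m\|_{M^p}\le\|m\|_{M^\infty}$. On a product of compact subsets of manifolds, $\|m\|_{M^\infty}$ is controlled by finitely many derivatives of $m$.

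A family of rectangles $A_i\times B_i$ is \emph{block diagonal} if the $A_i$ are disjoint and the $B_i$ are disjoint. If $m$ is supported on such a family, its norm is the supremum of the norms of its restrictions to the rectangles. For interpolation of noncommutative $L^p$-spaces, we refer to \cite{PX}.

\subsection{The $\apschur$}\label{subsec:ap}
For a function $\varphi$ on a locally compact group $G$, put $\check\varphi(g,h)=\varphi(g^{-1}h)$. The group has the $\apschur$ if there is a net $(\varphi_\alpha)$ in the Fourier algebra $A(G)$, tending to $1$ uniformly on compacta, such that the Schur multipliers $\check\varphi_\alpha$ are uniformly completely bounded on $S^p(L^2(G))$. For continuous $\varphi$, this completely bounded norm equals $\|\check\varphi\|_{M^p}$ \cite[Theorem 1.19]{LdlS}. It suffices to find the net in $C_c(G)$, since convolution with a probability density in $C_c(G)$ maps $C_c(G)$ into $A(G)$ and does not increase this norm. The property is the same for $p$ and its conjugate exponent $p'$, and it is the same for $G$ and for a lattice in $G$ \cite[Proposition 2.3 and Theorem 2.5]{LdlS}.

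\subsection{Frequencies}
Suppose that the rows and columns of a finite matrix carry labels in $\bbR^k$, not necessarily distinct. The \emph{frequency} of an entry is its row label minus its column label. Functions of the frequency act as Schur multipliers. Characters of $\bbR^k$ act by conjugation with diagonal unitaries, so they are isometric on $S^p$ and respect products, adjoints and functional calculus. Fourier inversion therefore gives the following principle.
\begin{itemize}
\item[(H)] H\"older's inequality for a product of matrices remains true, up to a constant, if one inserts in the defining sum a $C_c^\infty$-function of finitely many linear forms in the frequencies of the factors. The constant depends on the support and finitely many derivatives of the function, but not on the linear forms.
\end{itemize}
On $\bbR^3$, let $\Delta_i(\xi)=\gamma(2^{i-1}\xi)-\gamma(2^i\xi)$. If $2\le p<\infty$ and the entries of $Z$ of frequency zero vanish, then
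\begin{equation}\label{eq:LP}
\|Z\|_p^2\approx\Big\|\sum_i|\Delta_iZ|^2\Big\|_{p/2}+\Big\|\sum_i|(\Delta_iZ)^*|^2\Big\|_{p/2}.
\end{equation}
This Littlewood--Paley inequality is a standard consequence of the Mikhlin theorem for Schur multipliers (see \cite{CGPT}) and the noncommutative Khintchine inequality (see \cite{PX}).

\subsection{Localization}
Let $\langle\cdot,\cdot\rangle$ be a symmetric bilinear form of signature $(3,2)$ on $\bbR^5$. The group $G_0=\SO_0(3,2)$ is the adjoint group of $\Sp(2,\bbR)$. Let $K=\SO(3)\times\SO(2)$, and let $d(g,h)$ be the distance between $gK$ and $hK$ in the symmetric space. It is comparable to $\log\|g^{-1}h\|$, for the operator norm of a $K$-invariant Euclidean norm.

\begin{lem}\label{lem:loc}
There is a constant $C_0$ such that for every $R>0$ there is a set $\Theta_R\subset G_0\times G_0$ with $\{d\le R\}\subset\Theta_R\subset\{d\le C_0R\}$ that is a disjoint union of at most $C_0$ block diagonal families of rectangles $A\times B$ with $\operatorname{diam}(A\cup B)\le C_0R$. In particular, $\|1_{\Theta_R}\|_{M^\infty}\le C_0$.
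\end{lem}
\begin{proof}
Homogeneous Hadamard manifolds have finite Nagata dimension \cite{LS}. Hence $G_0/K$ can be partitioned into sets $A$ of diameter $\lesssim R$, coloured with a bounded number of colours, such that sets of the same colour are more than $3R$ apart. Let $B$ be the closed $R$-neighbourhood of $A$, and pull back to $G_0$.
\end{proof}

\section{The group $\SO_0(3,2)$ has the $\apschur$ for $2<p<3$}\label{sec:adjoint}
In this section, $2<p<3$, and constants may depend on $p$.

\begin{thm}\label{thm:adjoint}
There is a sequence of functions $\varphi\in C_c(G_0)$, eventually equal to $1$ on every compact set, along which $\|\check\varphi\|_{M^p}$ is bounded.
\end{thm}

A \emph{profile} is a smooth function $\Phi$ on $\bbR$ whose derivative has compact support. For $N\ge2$, put $\Phi_N(h)=\Phi(N^{-1}\log|h|)$, extended continuously to $h=0$. In the estimates below, constants may depend on an interval containing the support of $\Phi'$, and they depend linearly on some $C^k$-norm of $\Phi$.

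\begin{prp}\label{prp:cone}
Let $\Phi$ be a profile and $C>0$. On the set of isotropic vectors in $\bbR^5$ with Euclidean norm in $[e^{-CN},e^{CN}]$, we have
\[
\|\Phi_N(\langle x,y\rangle)\|_{M^p}\lesssim(\log N)^{2/3}.
\]
\end{prp}

We first explain why this implies the theorem.

\begin{proof}[Proof of Theorem \ref{thm:adjoint} using Proposition \ref{prp:cone}]
Choose a profile $0\le\Phi\le1$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and a basis $e_1,\dots,e_5$ of isotropic vectors. With $N=2^n$, put
\begin{align*}
\varphi_n(g)&=\int_{K\times K}\prod_{a,b=1}^5\Phi_N(\langle ke_a,gk'e_b\rangle)\,dk\,dk',\\
\psi_n(g)&=\int_{K\times K}\Phi_N(\langle ke_1,gk'e_1\rangle)^{25}\,dk\,dk'.
\end{align*}
Then $\varphi_n(g)=1$ if $\log\|g\|\le N-C$, and $\varphi_n(g)=0$ if $\log\|g\|\ge2N+C$.

Each orbit $Ke_a$ spans $\bbR^5$. Hence the functions $\langle ke_a,Ak'e_b\rangle$ with $A\in M_5(\bbR)$, $\|A\|=1$, form a compact family of nonzero real analytic functions on the connected manifold $K\times K$. Their orders of vanishing are bounded, so the logarithms of their moduli are bounded in $L^1(K\times K)$. It follows that both $\varphi_n(g)$ and $\psi_n(g)$ are equal to $\Phi(N^{-1}\log\|g\|)^{25}+O(N^{-1})$.

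Restrict $\check\varphi_n$ and $\check\psi_n$ to a set of diameter $\lesssim N$. After a left translation, Proposition \ref{prp:cone} applies to the vectors $gke_a$ and $hk'e_b$. For every exponent in $(2,3)$, it bounds the norm of $\check\psi_n$ by $Cn^{2/3}$ and that of $\check\varphi_n$ by $Cn^{17}$. The difference has $M^2$-norm $O(2^{-n})$. Interpolating between $2$ and an exponent in $(p,3)$, we see that its $M^p$-norm is bounded. By Lemma \ref{lem:loc}, we conclude that $\|\check\varphi_n\|_{M^p}\lesssim n^{2/3}$ on all of $G_0$.

Fix $\delta>0$ so small that, for large $n$, the kernel $\check\varphi_n$ equals $1$ on $\Theta_{\delta N}$ and vanishes outside $\Theta_{N/\delta}$. Let $\theta_n$ be the indicator function of $\Theta_{N/\delta}\setminus\Theta_{\delta N}$, so that $\check\varphi_n=1_{\Theta_{\delta N}}+\theta_n\check\varphi_n\theta_n$. The $\theta_n$ have bounded $M^\infty$-norms, and their supports have bounded overlap. Interpolation between $S^2$ and $S^\infty$ gives
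\[
\Big\|\sum_n\theta_nY_n\Big\|_p\lesssim\Big(\sum_n\|Y_n\|_p^{p'}\Big)^{1/p'},\qquad
\Big(\sum_n\|\theta_nX\|_p^p\Big)^{1/p}\lesssim\|X\|_p.
\]
Therefore $\varphi=\frac1m\sum_{m<n\le2m}\varphi_n$ satisfies
\[
\|\check\varphi\|_{M^p}\lesssim1+m^{-1}\,m^{\frac23}\,m^{\frac1{p'}-\frac1p}=1+m^{\frac23-\frac2p}\le2 .
\]
Letting $m\to\infty$ gives the required sequence.
\end{proof}

We now reduce Proposition \ref{prp:cone} to the wave estimate. Let $\epsilon_0>0$ be a small absolute constant, to be fixed in Section \ref{sec:wave}. A \emph{wave} is a finite matrix whose rows have labels in $[1,1+\epsilon_0]\times[-1,1]$ and whose columns have labels in $[-\epsilon_0,0]\times[-1,1]$. We write its frequencies as $(r,ru)$, so that $1\le r\le2$ and $|u|\le2$. Let $U_t$ be multiplication by $e^{itru^2}$.

Let $(\tau_i)_{i\in\bbZ}$ be independent random variables, uniform on $[-1,1]$, and put $T_j=\sum_{i\le j}4^i\tau_i$. Then $T_j$ has the law of $4^jT_0$. The density of $T_0$ is smooth, supported in $[-2,2]$, and equal to $\frac12$ on $[-\frac23,\frac23]$.

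\begin{prp}\label{prp:wave}
For every wave $X$ and every integer $N\ge2$,
\[
\frac1N\sum_{J=1}^N\bbE\|U_{T_J}X\|_3^3\lesssim(\log N)^{1/2}\,\|X\|_\infty\|X\|_2^2 .
\]
\end{prp}

This is proved in Section \ref{sec:wave}. It says that the linear map $X\mapsto(U_{T_J}X)$ has norm $\lesssim(\log N)^{1/6}$ from the Lorentz class $S^{3,1}=(S^\infty,S^2)_{2/3,1}$ to $L^3$. The map is isometric on $S^2$, so real interpolation yields
\begin{equation}\label{eq:wavep}
\frac1N\sum_{J=1}^N\bbE\|U_{T_J}X\|_p\lesssim(\log N)^{1/6}\|X\|_p .
\end{equation}

Put $Q(r,\zeta,w)=rw-\zeta^2$. We realize the bilinear form on $\bbR\times\bbR^3\times\bbR$ in such a way that $\iota(x)=(1,x,Q(x))$ satisfies $\langle\iota(x),\iota(y)\rangle=Q(x-y)$. Then $\iota$ induces an open embedding of $\bbR^3$ in the compact manifold $\mathcal Q$ of isotropic lines.

\begin{lem}\label{lem:sep}
If the lines $\bbR x$ and $\bbR y$ are restricted to two fixed disjoint compact subsets of $\mathcal Q$, then Proposition \ref{prp:cone} holds with the bound $(\log N)^{1/6}$.
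\end{lem}
\begin{proof}
Consider first points $x\in[1,1+\epsilon_0]\times[-1,1]^2$ and $y\in[-\epsilon_0,0]\times[-1,1]^2$. Write $x-y=(r,ru,w)$ and $h=w-ru^2$, so that $Q(x-y)=rh$ and $|h|\le6$. Choose an even $\psi\in C_c^\infty(\bbR\setminus\{0\})$ with $\sum_{J\ge1}\psi(4^Jh)=1$ for $0<|h|\le6$, and define
\[
m_J(4^Jh)=\int_{-\infty}^h\Phi_N'(s)\psi(4^Js)\,ds .
\]
The integrand is odd, so the functions $Nm_J$ are bounded in $C_c^\infty(\bbR)$. They vanish for $J>CN$, and $\Phi_N-\sum_Jm_J(4^J\cdot)$ is a bounded constant on $[-6,6]$. We have $e^{ith}=e^{itw}U_{-t}$, and $e^{itw}$ is a character. The measure $(1+|t|)^{-3}dt$ is dominated by a multiple of $\sum_{k\ge0}16^{-k}\mathrm{law}(T_k)$. Hence, by Fourier inversion and \eqref{eq:wavep},
\[
\|\Phi_N(h)X\|_p\lesssim\|X\|_p+\sum_{k\ge0}\frac{16^{-k}}N\sum_{1\le J\le CN+k}\bbE\|U_{T_J}X\|_p\lesssim(\log N)^{1/6}\|X\|_p .
\]

Next, a bound that holds for all profiles persists if we add to the argument of $\Phi$ a bounded real function $a(x,y)$ for which $\|e^{i\lambda a}\|_{M^\infty}$ grows polynomially in $\lambda$. To see this, cut off $a\mapsto\Phi(s+a)$ and expand it in a Fourier series; the coefficients are profiles in $s$ with rapidly decreasing norms. We may thus multiply $h$ by $r$, and by scalars of size $e^{O(N)}$ that depend only on $x$ or only on $y$.

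This proves the bound near one pair of distinct orthogonal isotropic lines, and hence, by Witt's theorem, near every such pair. Near a non-orthogonal pair, $\log|\langle x,y\rangle|$ is smooth on unit vectors, and the norm is bounded. The lemma follows by compactness.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:cone}]
By Lemma \ref{lem:sep} and its proof, it remains to treat a neighbourhood of the diagonal of $\mathcal Q\times\mathcal Q$, that is, the symbol $m=\Phi_N(Q(x-y))$ for $x,y$ in a ball of diameter $1$ in $\bbR^3$. Subtracting a constant, we assume that $\Phi$ vanishes near $-\infty$. Then $Z_i=\Delta_imX$ vanishes unless $0\le i<2^k$, where $k\lesssim\log N$. By \eqref{eq:LP} and symmetry, it suffices to prove
\begin{equation}\label{eq:col}
\Big\|\sum_i|Z_i|^2\Big\|_{p/2}\lesssim(\log N)^{4/3}\|X\|_p^2 .
\end{equation}

Let $P_i$ be the conditional expectation that keeps the entries $(y,y')$ for which $y$ and $y'$ lie in the same dyadic cube of side $2^{-i-6}$. Each row of $Z_i$ meets boundedly many such cubes, so $|Z_i|^2\le CP_i(|Z_i|^2)$. For an interval $I$ of integers, put
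\[
P_I=P_{\max I},\qquad Y_I=\sum_{i\in I}|Z_i|^2,\qquad X_I=\sum_{\operatorname{dist}(i,I)\le1}\Delta_iX .
\]
Let $B$ be one of the cubes defining $P_I$, and let $1_B$ be the corresponding diagonal projection. The nonzero rows of $X_I1_B$ have labels outside $3B$. After translating and dilating $B$ to the unit cube, Lemma \ref{lem:sep} applies to this matrix. Together with \eqref{eq:LP}, this gives
\[
\|P_IY_I\|_{p/2}^{p/2}\lesssim\sum_B\|m(X_I1_B)\|_p^p\lesssim(\log N)^{p/6}\sum_B\|X_I1_B\|_p^p\le(\log N)^{p/6}\|X_I\|_p^p .
\]

We conclude as in the Rademacher--Menshov theorem. Let $I_0=[0,2^k)$, and write $\hat I$ for the parent of a dyadic interval $I\subsetneq I_0$. Then
\[
\sum_iP_i(|Z_i|^2)=P_{I_0}Y_{I_0}+\sum_{l=0}^{k-1}\ \sum_{|I|=2^l}(P_I-P_{\hat I})P_IY_I .
\]
For fixed $l$, the maps $P_I-P_{\hat I}$ are mutually orthogonal projections on $S^2$, of norm at most $2$ on $S^1$. By interpolation, the inner sum has $S^{p/2}$-norm at most $2(\sum_I\|P_IY_I\|_{p/2}^{p/2})^{2/p}$. Interpolation between $S^2$ and $S^\infty$ also gives $\sum_{|I|=2^l}\|X_I\|_p^p\lesssim\|X\|_p^p$. Each of the $k+1$ terms therefore has norm $\lesssim(\log N)^{1/3}\|X\|_p^2$, which proves \eqref{eq:col}.
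\end{proof}

\section{The wave estimate}\label{sec:wave}
In this section, we prove Proposition \ref{prp:wave}. Here $\langle\cdot,\cdot\rangle$ denotes the inner product of $S^2$.

\subsection{Notation}
For waves $X,Y$ with the same labels and a function $m$ of two frequencies, put
\[
m[X,Y]_{yy'}=\sum_xm(\xi_1,\xi_2)\,\overline{X_{xy}}\,Y_{xy'},\qquad m[X]=m[X,X],
\]
where $\xi_1=(r_1,r_1u_1)$ and $\xi_2=(r_2,r_2u_2)$ are the frequencies of the entries $(x,y)$ and $(x,y')$. Thus $1[X,Y]=X^*Y$. The entry $(y,y')$ has frequency $(\rho,\beta)=\xi_2-\xi_1$, and $|\rho|\le\epsilon_0$. Every construction below has a \emph{mirror image}, marked by $\sharp$, in which $X^*Y$ is replaced by $YX^*$ and $|Z|$ by $|Z^*|$. It obeys the same estimates, with the same proofs.

Fix an integer $j$, called the \emph{level}. For $v\in\bbZ$, define a linear form and a character by
\[
\sigma_v(\rho,\beta)=2^j\beta-v\rho,\qquad V^v_t(\rho,\beta)=e^{it(2^{j+1}v\beta-v^2\rho)} .
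\]
On waves, $\sigma_v=r(2^ju-v)$ and $U_{4^jt}=V_t^v\,e^{it\sigma_v^2/r}$. To a pair $(\xi_1,\xi_2)$ we attach
\[
q=2^j\sqrt{r_1r_2}\,(u_2-u_1),\qquad c=2^j\,\frac{\sqrt{r_1}\,u_1+\sqrt{r_2}\,u_2}{\sqrt{r_1}+\sqrt{r_2}} .
\]
Direct computation gives $q=2^j\beta-c\rho$ and $4^j(r_2u_2^2-r_1u_1^2)=2^{j+1}c\beta-c^2\rho$. Hence, with $\sigma_v$ and $V_t^v$ evaluated at $\xi_2-\xi_1$,
\begin{equation}\label{eq:phase}
q=\sigma_v+\rho(v-c),\qquad e^{i4^jt(r_2u_2^2-r_1u_1^2)}=V_t^v\,e^{it(c-v)(q+\sigma_v)} .
\end{equation}
We will also use that for $k\ge1$ and real $\sigma,\rho$, the following set is a union of at most two intervals, and
\begin{equation}\label{eq:sublevel}
|\{n\in\bbR:|n(2\sigma-\rho n)|\le k\}|\lesssim\frac k{|\sigma|+|\rho|^{1/2}} .
\end{equation}
Indeed, its measure is always $\lesssim(k/|\rho|)^{1/2}$, and if $2k|\rho|\le\sigma^2$, the polynomial has derivative at least $|\sigma|$ in modulus on the set.

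A \emph{bump} at $v$ is a smooth function of $r$ and $2^ju-v$, with support and derivatives bounded uniformly in $j$ and $v$. We use the same word for functions of several frequencies. A bump is a smooth function of the linear forms $r$ and $\sigma_v$, so (H) applies to it. By \eqref{eq:phase}, we also have:
\begin{itemize}
\item[(H$'$)] Let $n\in C_c^\infty(\bbR)$ and $s\ge0$. On pairs with $|\rho|\le2^{-s}$, principle (H) applies, uniformly in $s$, to the product of $n(2^sq)$ with a bump at $v$.
\end{itemize}
Indeed, $2^sq=2^s\sigma_v+2^s\rho(v-c)$, and we may use $2^s\sigma_v$ and $2^s\rho$ as additional linear forms.

Fix a real $\omega\in C_c^\infty(-1,1)$ with $\sum_v\omega(\cdot-v)^2=1$, and put $\omega_v=\omega_{j,v}=\omega(2^ju-v)$. A wave $X$ is \emph{$M$-bounded at level $j$} if $\|\omega_vX\|_\infty\le M$ for all $v$. Since $X=\sum_v\omega_v^2X$, the same then holds for all bumps, up to a constant. Moreover, if $|t|\le2$ and $d\ge0$, then $U_{4^jt}X$ is $C2^dM$-bounded at level $j-d$. Every wave is $C\|X\|_\infty$-bounded at every level.

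Finally, fix an even smooth function $0\le\kappa\le1$, equal to $1$ on $[-2,2]$ and supported in $[-4,4]$, such that $\sqrt{1-\kappa^2}$ is smooth. For $l\in\{1,6\}$, the function $\eta^{(l)}=(\kappa^2-\kappa(2^l\cdot)^2)^{1/2}$ is smooth. Put $\eta=\eta^{(6)}$. We write $\kappa_j$, $\eta^{(l)}_j$ and $\eta_j$ for these functions evaluated at the parameter $q$ of level $j$. For a random wave $F$, let
\[
\cF_j(F)=\bbE\|\kappa_j[F]\|_2^2+\bbE\|\kappa_j[F]^\sharp\|_2^2 .
\]
This is a smooth version of the fourth moment of the square function of $F$ for angular sectors of width $2^{-j}$.

\subsection{Estimates at one level}
The proof of the first lemma adapts the wave envelope decomposition of \cite{GWZ}.

\begin{lem}\label{lem:initial}
For every wave $X$, we have $\sum_{J=1}^N\cF_J(U_{T_J}X)\lesssim N\|X\|_\infty^2\|X\|_2^2$.
\end{lem}
\begin{proof}
Majorize the density of $T_0$ by $|\phi|^2$, where $\phi$ is a Schwartz function with spectrum in $[-1,1]$. At level $J$, put $\Gamma_0=1$, $\Gamma_d=\gamma(4^d\rho,2^dq)$ for $1\le d\le J$, and $\Gamma_{J+1}=0$. Then $\kappa_J$ is the sum of the symbols
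\[
m_{d,v}=\kappa(q)(\Gamma_d-\Gamma_{d+1})\,\omega_{J-d,v}(u_1)^2,\qquad 0\le d\le J,\ v\in\bbZ .
\]
Fix an entry and a frequency dual to $t$. Suppose that two pairs, with parameters $(q,c)$ and $(q',c+n)$, contribute there to the Fourier transform of $\phi(t)\kappa_J[U_{4^Jt}X]$. Then $q'=q-\rho n$ and $|n(2q-\rho n)|\le2$, so $|q^2-q'^2|\le2|\rho|$. For $d<J$, we have $|q|+|\rho|^{1/2}\approx2^{-d}$ on the support of $m_{d,v}$. Thus boundedly many $d$ occur, and by \eqref{eq:sublevel} each occurs with boundedly many $v$. For $d=J$, there are only boundedly many $v$ in all. By Plancherel's theorem,
\[
\bbE\|\kappa_J[U_{T_J}X]\|_2^2\lesssim\sum_{d,v}\int|\phi(t)|^2\,\|m_{d,v}[U_{4^Jt}X]\|_2^2\,dt .
\]

Now use the variables of level $i=J-d$. By \eqref{eq:phase}, the symbol $m_{d,v}$ times the phase coming from $U_{4^Jt}$ is, up to a character of $\xi_2-\xi_1$, a $C_c^\infty$-function of $r_2$, $\sigma_v(\xi_2)$, $4^d\rho$ and $4^d\sigma_v(\rho,\beta)$. Its derivatives grow polynomially in $t$. If $i\ge1$, it vanishes unless $|(\rho,\sigma_v)|\approx4^{-d}$. Let $\Pi_d$ be the projection on these frequencies, or the identity if $i=0$. By Fourier inversion, the term $(d,v)$ is
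\[
\lesssim\int_{\bbR^2}(1+|z|)^{-3}\,\big\|\Pi_d\big(X_{i,v}^*\,\alpha_z(X_{i,v})\big)\big\|_2^2\,dz ,
\]
where $X_{i,v}$ is $X$ multiplied by a wide bump at $v$, and $\alpha_z$ is the character with phase $z_1r+z_2\sigma_v$. For fixed $i\ge1$ and $v$, the projections $\Pi_d$ have bounded overlap. The sum over $d$ and $v$ is therefore $\lesssim\sum_v\|X_{i,v}\|_\infty^2\|X_{i,v}\|_2^2\lesssim\|X\|_\infty^2\|X\|_2^2$. The terms with $i=0$ obey the same bound for each $J$.
\end{proof}

A \emph{packet sum} at level $j$ is a function $E(t)=\sum_vV_t^ve_v(t)$, where the matrices $e_v(t)$ are indexed by pairs of columns, are smooth in $t$, and have frequencies in $\{|\sigma_v|\lesssim1\}$. We put $\|e_v\|_{(p)}=\sup\{\|\partial_t^ne_v(t)\|_p:|t|\le2,\ n\le2\}$, and we evaluate packet sums at the random time $t=4^{-j}T_j$. Let $\gamma_0=1-\gamma(2\,\cdot)$ and $\gamma_s=\gamma(2^s\cdot)-\gamma(2^{s+1}\cdot)$ for $s\ge1$, as functions of $(\rho,\sigma_v)$.

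\begin{lem}\label{lem:packets}
Let $E$ be a packet sum at level $j$, let $X$ be $M$-bounded at level $j$, let $F=U_{T_j}X$, and let $s\ge0$.
\begin{itemize}
\item[(a)] If $|(\rho,\sigma_v)|\gtrsim2^{-s}$ on the frequencies of each $e_v$, then $\bbE\|E\|_2^2\lesssim2^s\sum_v\|e_v\|_{(2)}^2$.
\item[(b)] If the frequencies of each $e_v$ lie in the support of $\gamma_s$, then
\[|\bbE\langle E,(\kappa_j-\eta_{j+s})[F]\rangle|\lesssim2^sM^2\textstyle\sum_v\|e_v\|_{(1)}.\]
\item[(c)] If $|\sigma_v|\le1$ on the frequencies of each $e_v$, then
\[|\bbE\langle E,(1-\kappa_j)[F]\rangle|\lesssim M^2\textstyle\sum_v\|e_v\|_{(1)}.\]
\end{itemize}
\end{lem}
\begin{proof}
(a) At a fixed entry, the time frequencies of $V_t^{v+n}$ and $V_t^v$ differ by $\lambda_n=n(2\sigma_v-\rho n)$. Integrating by parts twice, we bound the corresponding cross term by $(1+|\lambda_n|)^{-2}$ times the Sobolev norms of order two of the two entries. By \eqref{eq:sublevel}, $\sum_n(1+|\lambda_n|)^{-2}\lesssim2^s$. Apply Schur's test, and sum over the entries.

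(b) Fix $v$, and insert $1=\sum_{v'}\omega_{v'}(u_1)^2$. Only pairs with $|\rho|\le2^{-s}$ contribute. By (H$'$), each $v'$ contributes $\lesssim M^2\|e_v\|_{(1)}$, which suffices for $|v-v'|\le C2^s$.

For the other $v'$, the identity $\sigma_v-\sigma_{v'}=\rho(v'-v)$ gives $|\rho|\le2^{-s-4}$ if $C$ is large, and hence $|\sigma_v|\ge2^{-s-3}$. The function $\kappa(q)-\eta(2^sq)$ vanishes unless either $|q|\le2^{-s-4}$, or $s\ge1$ and $|q|\ge2^{1-s}\ge2|\sigma_v|$. So $|q+\sigma_v|\gtrsim|q|+2^{-s}$. By \eqref{eq:phase}, two integrations by parts in $t$ produce the factor $(c-v)^{-2}(q+\sigma_v)^{-2}$. Decompose smoothly into the regions $|q|+2^{-s}\approx2^{-s'}$ with $0\le s'\le s$. By (H$'$), with the additional linear form $2^s\sigma_v$, such a region contributes $\lesssim4^{s'}|v-v'|^{-2}M^2\|e_v\|_{(1)}$. Sum over $s'$ and $v'$.

(c) Write $1-\kappa_j=\sum_{d\ge1}(\kappa_{j-d}-\kappa_{j-d+1})$. In the $d$-th term, $2^d\le|q|\le2^{d+2}$. Hence $|q\pm\sigma_v|\ge2^{d-1}$, and $|c-v|\ge2^{d-1}/\epsilon_0$ by \eqref{eq:phase}. Insert $\sum_{v'}\omega_{j-d,v'}(u_1)^2$. If $\epsilon_0$ is small, only $v'$ with $|2^dv'-v|\ge C2^d$ contribute, where $C$ is large. Integrate by parts twice, and recall that $F$ is $C2^dM$-bounded at level $j-d$. By (H), the term $(d,v')$ is $\lesssim(2^d|2^dv'-v|)^{-2}4^dM^2\|e_v\|_{(1)}$, which is summable.
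\end{proof}

We next define the \emph{truncation} of a wave $X$ at level $j$. Write the polar decomposition $\omega_vX=w_v|\omega_vX|$, and put
\[
R_v=w_v(|\omega_vX|-1)_+,\qquad B=\sum_v\omega_vR_v,\qquad X'=X-B=\sum_v\omega_v(\omega_vX-R_v).
\]
We have $\|\omega_vX-R_v\|_\infty\le1$. Hence there is an absolute constant $M_0\ge1$ such that $X'$ is $M_0$-bounded at level $j$, and $U_{4^jt}X'$ is $M_0$-bounded at level $j-1$ for $|t|\le1$. Also $\|X'\|_2^2\le\sum_v\|\omega_vX-R_v\|_2^2$, which gives
\begin{equation}\label{eq:mass}
\mu:=\sum_v\big(\|R_v\|_1+\|R_v\|_2^2\big)\le\|X\|_2^2-\|X'\|_2^2 .
\end{equation}

\begin{lem}\label{lem:step}
Let $X$ be $M$-bounded at level $j$, where $M\ge1$. Put $F=U_{T_j}X$, $F'=U_{T_j}X'$ and $W=\kappa_j[F]+\kappa_j[F']$. There are packet sums $E_s$, $s\ge0$, with frequencies in $\{|\rho|\le2^{-s}\}$ and
\begin{equation}\label{eq:Es}
\bbE\|E_s\|_2^2\lesssim2^{-s}M^2\mu,\qquad|\bbE\langle E_s,W-\eta_{j+s}[F]-\eta_{j+s}[F']\rangle|\lesssim M^3\mu,
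\end{equation}
such that $\cE=CM^2\mu+\sum_s\big(|\bbE\langle E_s,W\rangle|+|\bbE\langle E_s^\sharp,W^\sharp\rangle|\big)$ satisfies
\begin{equation}\label{eq:step}
\big(\bbE\|F\|_3^3-\bbE\|F'\|_3^3\big)_+\le C\big(\cF_j(F)-\cF_j(F')+\cE\big).
\end{equation}
\end{lem}
\begin{proof}
Let $\alpha_z^v$ be the character with phase $z_1\rho+z_2\sigma_v$. For $|t|\le2$, we have $U_{4^jt}\,\omega_v=V_t^v\int k_t(z)\alpha_z^v\,dz$ on waves, where the $k_t$ form a bounded family of Schwartz functions, independent of $j$ and $v$. Choose a Schwartz probability density $k$ with $|k_t|\lesssim k$ whose Fourier transform is supported in the unit disc; a rapidly convergent sum of translates of one nonnegative band-limited function will do. The map $\cK_v=\int k(z)\alpha_z^v\,dz$ preserves positivity.

For every matrix $Z$, the polar decomposition and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:three}
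2|\Tr(|F|F^*Z)|\le\Tr(|Z|\,|F|^2)+\Tr(|Z^*|\,|F^*|^2).
\end{equation}
By convexity, $\|F\|_3^3-\|F'\|_3^3\le3\re\Tr(|F|F^*(F-F'))$. Applying \eqref{eq:three} to $Z=V_t^v\alpha_z^vR_v$, we obtain
\begin{equation}\label{eq:overlap}
\bbE\|F\|_3^3-\bbE\|F'\|_3^3\lesssim\mathcal O+\mathcal O^\sharp,\qquad\mathcal O=\sum_v\bbE\big\langle V_t^v\cK_v|R_v|,|F|^2\big\rangle\ge0 .
\end{equation}

It remains to bound $\mathcal O$ by the decrease of $\cF_j$. Let $Z$ be $CM$-bounded, and let $Z_v$ be arbitrary waves. The symbols
\[
\kappa(q)\,\omega_v(u_2)\,e^{it(c-v)(q+\sigma_v)}\qquad\text{and}\qquad\omega_v(u_1)\int k(z)e^{i(z_1\rho+z_2\sigma_v)}dz
\]
are bumps at $v$ that agree when $\xi_1=\xi_2$. Their difference is thus $\rho m'+\sigma_vm''$, with bumps $m',m''$ that are smooth in $t$. By \eqref{eq:phase} and (H),
\begin{equation}\label{eq:comm}
\kappa_j\Big[U_{4^jt}Z,\,U_{4^jt}\sum_v\omega_vZ_v\Big]=\sum_vV_t^v\Big(\cK_v\big((\omega_vZ)^*Z_v\big)+\rho e_v'+\sigma_ve_v''\Big),
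\end{equation}
where $\|e_v'\|_{(p)}+\|e_v''\|_{(p)}\lesssim M\|Z_v\|_p$ for $p=1,2$.

We have $\kappa_j[F]-\kappa_j[F']=2\re\kappa_j[F,U_{T_j}B]-\kappa_j[U_{T_j}B]$. To the first term, apply \eqref{eq:comm} with $(Z,Z_v)=(X,R_v)$, noting that $(\omega_vX)^*R_v=|R_v|+|R_v|^2$. The self-adjoint matrix $\kappa_j[U_{T_j}B]$ is given by \eqref{eq:comm} both for $(B,R_v)$ and for $(B,\omega_vB)$; use twice the real part of the first expression minus the second. The result is
\[
\kappa_j[F]-\kappa_j[F']=\sum_vV_t^v\cK_vD_v+E,\qquad D_v=2|R_v|+|R_v|^2+|R_v-\omega_vB|^2 .
\]
Here $E=\sum_vV_t^v(\rho e_v'+\sigma_ve_v'')$, with new coefficients whose $(1)$-norms have sum $\lesssim M\mu$ and whose squared $(2)$-norms have sum $\lesssim M^2\mu$. Let $E_s$ be obtained by inserting $\gamma_s(\rho,\sigma_v)$, so that $E=\sum_sE_s$. Because of the factors $\rho$ and $\sigma_v$, its coefficients gain a factor $2^{-s}$. Now \eqref{eq:Es} follows from Lemma \ref{lem:packets}(a) and (b).

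Finally, pair the last identity with $W$. We have $\sum_v\|D_v\|_1\lesssim\mu$. By Lemma \ref{lem:packets}(c), we may replace $W$ by $|F|^2+|F'|^2$ in the pairing with $\sum_vV_t^v\cK_vD_v$, at a cost $O(M^2\mu)$. Since $D_v\ge2|R_v|$, we get
\[
\bbE\|\kappa_j[F]\|_2^2-\bbE\|\kappa_j[F']\|_2^2\ge2\mathcal O-CM^2\mu-|\bbE\langle E,W\rangle| .
\]
Adding the mirror image and using \eqref{eq:overlap} proves \eqref{eq:step}.
\end{proof}

\subsection{Iteration over the levels}
Let $J\ge1$, and let $X$ be $M_0$-bounded at level $J$. Put $X_J=X$, and for $j=J,\dots,1$ let
\[
X_{j-1}=U_{4^j\tau_j}X_j',
\]
where $X_j'$ is the truncation of $X_j$ at level $j$. The random wave $X_j$ is $M_0$-bounded at level $j$ and independent of $T_j$. Put $F_j=U_{T_j}X_j$, and note that $F_{j-1}=U_{T_j}X_j'$. We may therefore apply the previous lemmas to $F_j$ and $F_{j-1}$ after conditioning on $X_j$. Let $\mu_j$ be the expectation of the quantity $\mu$ in \eqref{eq:mass} for the truncation of $X_j$. Then
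\begin{equation}\label{eq:summu}
\sum_{j=1}^J\mu_j\le\|X\|_2^2 .
\end{equation}

To control the change of level in $\cF_j$, we use quartic forms
\[
\Lambda[m](Y)=\sum_{x,x',y,y'}m(\xi_1,\xi_2,\xi_3,\xi_4)\,\overline{Y_{xy}}\,Y_{xy'}\,Y_{x'y}\,\overline{Y_{x'y'}} ,
\]
where $\xi_1,\dots,\xi_4$ are the frequencies of the four entries, in this order. Only the values of $m$ on $\{\xi_2-\xi_1=\xi_4-\xi_3\}$ matter. For real $n$, we have $\|n[Y]\|_2^2=\Lambda[n(\xi_1,\xi_2)n(\xi_3,\xi_4)](Y)$, and the mirror image interchanges $\xi_2$ and $\xi_3$. At level $j$, put $\Omega=4^j(r_2u_2^2+r_3u_3^2-r_1u_1^2-r_4u_4^2)$. If $q_{ab},c_{ab}$ are the parameters of the pair $(\xi_a,\xi_b)$, the computation preceding \eqref{eq:phase} gives
\begin{equation}\label{eq:Omega}
\Omega=(c_{12}-c_{34})(q_{12}+q_{34}),\qquad q_{34}-q_{12}=\rho\,(c_{12}-c_{34}).
\end{equation}
Call a symbol \emph{tame} at level $j$ if it has the form $\sum_{v,v'}(1+|v-v'|)^{-2}m_{v,v'}$, where $m_{v,v'}$ is a bump with $\xi_1,\xi_2$ at $v$ and $\xi_3,\xi_4$ at $v'$, or if it is the sum of such a symbol and the mirror image of another.

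\begin{lem}\label{lem:offshell}
If the symbols $m_j$ are uniformly tame at level $j$, then
\[
\sum_{j=0}^J\big|\bbE\,\Lambda[\Omega^2m_j](F_j)\big|\lesssim\|X\|_2^2 .
\]
\end{lem}
\begin{proof}
Let $i\ge j$ and $|t|\le2\cdot4^i$. The waves $U_tX_i$ and $U_tX_i'$ are $C2^{i-j}$-bounded at level $j$. Their difference is $\sum_vU_t\omega_{i,v}R_v$, and each summand meets boundedly many sectors of level $j$. Put the difference in $S^1$ and the other three factors in $S^\infty$. By (H),
\begin{equation}\label{eq:lip}
\bbE\sup_{|t|\le2\cdot4^i}\big|\Lambda[m_j](U_tX_i)-\Lambda[m_j](U_tX_i')\big|\lesssim8^{i-j}\mu_i .
\end{equation}
Similarly, $|\Lambda[m_j](U_tX)|\lesssim4^{J-j}\|X\|_2^2$ for $|t|\le2\cdot4^J$.

Now $\Lambda[\Omega^2m_j](U_tY)=-16^j\,\partial_t^2\Lambda[m_j](U_tY)$. Integrating by parts twice against the density of $T_i$ gains a factor $16^{j-i}$. Passing from $F_j$ to $F_J$ one step at a time, we get
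\[
\big|\bbE\,\Lambda[\Omega^2m_j](F_j)\big|\lesssim\sum_{j<i\le J}2^{j-i}\mu_i+4^{j-J}\|X\|_2^2 .
\]
Sum over $j$ and use \eqref{eq:summu}.
\end{proof}

The next lemma is a form of the biorthogonality argument of Fefferman and C\'ordoba.

\begin{lem}\label{lem:levels}
We have
\[
\sum_{j=0}^J\bbE\|\eta_j[F_j]\|_2^2+\sum_{j=0}^J|\cF_j(F_j)-\cF_{j+1}(F_j)|\lesssim\|X\|_2^2 .
\]
\end{lem}
\begin{proof}
Let $l\in\{1,6\}$ and $n(a,b)=\kappa(a)\kappa(b)-\kappa(2^la)\kappa(2^lb)$. The difference $n(a,b)-\eta^{(l)}(a)\eta^{(l)}(b)$ is a smooth symmetric function of $(a^2,b^2)$ that vanishes on the diagonal. So it equals $(a^2-b^2)^2\tilde n(a,b)$ with $\tilde n\in C_c^\infty(\bbR^2)$. By \eqref{eq:Omega},
\begin{equation}\label{eq:n}
n(q_{12},q_{34})=\eta^{(l)}(q_{12})\eta^{(l)}(q_{34})+\Omega^2\rho^2\tilde n(q_{12},q_{34}).
\end{equation}
The symbol $\rho^2\tilde n$ is tame, since $\rho=(q_{34}-q_{12})/(c_{12}-c_{34})$ when $|v-v'|$ is large. By Lemma \ref{lem:offshell}, it therefore suffices to bound $\sum_j\bbE\|\eta^{(l)}_j[F_j]\|_2^2$ and its mirror image.

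Let $\pi_j=\eta^{(l)}(q_{12})\eta^{(l)}(q_{34})1_{q_{12}q_{34}>0}$. Splitting $\eta^{(l)}$ according to the sign of its argument, we see that $\|\eta^{(l)}_j[Y]\|_2^2\le2\Lambda[\pi_j](Y)$. Put $A_j=\kappa(q_{12})\kappa(q_{34})$, at level $j$, and $d_j=A_jA_j^\sharp$. We claim that
\begin{equation}\label{eq:claim}
d_j-d_{j+l}-\pi_j-\pi_j^\sharp=\Omega^2\cdot(\text{a tame symbol}).
\end{equation}
Let $\epsilon>0$ be small, and split the left side smoothly into the regions $|\Omega|\ge\epsilon$ and $|\Omega|\le2\epsilon$. In the first region, we divide each term by $\Omega^2$. The quotients are tame, because $d_j$ and $d_{j+l}$ live where $|v-v'|\lesssim1$, and $|q_{12}+q_{34}|\approx1$ on the support of $\pi_j$.

In the second region, write $d_j-d_{j+l}=nA_j^\sharp+A_{j+l}n^\sharp$. If $n\ne0$, then $|q_{12}|\approx|q_{34}|\approx1$, as $|q_{12}^2-q_{34}^2|=|\rho\Omega|$ is small. If the two signs agree, \eqref{eq:Omega} gives $|c_{12}-c_{34}|+|q_{12}-q_{34}|\lesssim\epsilon$. Since $2^ju_1=c_{12}-\frac12q_{12}+O(\epsilon_0)$ and $2^ju_2=c_{12}+\frac12q_{12}+O(\epsilon_0)$, and likewise for $u_3$ and $u_4$, we get $|q_{13}|+|q_{24}|\lesssim\epsilon+\epsilon_0$. If the signs differ, \eqref{eq:Omega} gives $|c_{12}-c_{34}|\gtrsim1/\epsilon_0$.

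We now fix $\epsilon$ and $\epsilon_0$ so small that $A_j^\sharp$ and $A_{j+l}^\sharp$ both equal $1$ in the first case and $0$ in the second. In the second region, the left side of \eqref{eq:claim} is then $n1_{q_{12}q_{34}>0}-\pi_j$ plus its mirror image. By \eqref{eq:n}, this term equals $\Omega^2\rho^2\tilde n\,1_{q_{12}q_{34}>0}$. The indicator can be replaced by a smooth function, since $|q_{12}|\approx|q_{34}|\approx1$ wherever the term is nonzero. This proves the claim.

By \eqref{eq:claim} and Lemma \ref{lem:offshell}, it remains to bound $\sum_j\bbE\Lambda[d_{j+k}-d_{j+k+1}](F_j)$ for $0\le k<l$. This sum is the expectation of
\[
\Lambda[d_k](F_0)-\Lambda[d_{J+k+1}](F_J)+\sum_{j=1}^J\big(\Lambda[d_{j+k}](F_j)-\Lambda[d_{j+k}](F_{j-1})\big).
\]
The first two terms are $O(\|X\|_2^2)$ by (H). The rest is bounded by \eqref{eq:lip} with $i=j$ and by \eqref{eq:summu}.
\end{proof}

\begin{lem}\label{lem:bounded}
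If $X$ is $M_0$-bounded at level $J\ge1$, then
\[
\bbE\|U_{T_J}X\|_3^3\lesssim\cF_J(U_{T_J}X)+\log(2J)\,\|X\|_2^2 .
\]
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:step} to each $X_j$, and let $\cE_j$ be the expectation of the error $\cE$. Let $\cF^*$ be the maximum of $\cF_j(F_j)+\cF_j(F_{j-1})$ over $1\le j\le J$. At level $0$ there are boundedly many sectors, so $\|F_0\|_\infty\lesssim1$ and $\|F_0\|_3^3\lesssim\|X\|_2^2$. Sum \eqref{eq:step}, whose right side is nonnegative, over the levels from $J$ down to an arbitrary level, and use Lemma \ref{lem:levels}. This gives
\begin{equation}\label{eq:sum}
\bbE\|F_J\|_3^3+\cF^*\lesssim\cF_J(F_J)+\|X\|_2^2+\sum_{j=1}^J\cE_j .
\end{equation}

Let $S=\lceil\log_2(2J)\rceil$, let $\chi_s$ be the projection on the frequencies with $|\rho|\le2^{-s}$, and put
\[
h_{j,s}^2=\bbE\|\chi_s\eta_{j+s}[F_j]\|_2^2+\bbE\|\chi_s\eta_{j+s}[F_{j-1}]\|_2^2 .
\]
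We use both estimates of \eqref{eq:Es} for $s\le S$, and only the first for $s>S$. Omitting mirror images, we get
\begin{equation}\label{eq:Ej}
\cE_j\lesssim S\mu_j+\mu_j^{1/2}\sum_{s=0}^S2^{-s/2}h_{j,s}+2^{-S/2}(\mu_j\cF^*)^{1/2}.
\end{equation}

To estimate $h_{j,s}$, put $i=j+s$. For $j\le b\le\min(i,J)$, the difference
\[
\chi_s\big(\eta_i[F_b]-\eta_i[F_{b-1}]\big)=\chi_s\big(\eta_i[F_b,F_b-F_{b-1}]+\eta_i[F_b-F_{b-1},F_{b-1}]\big)
\]
is, given $X_b$, a packet sum at level $b$. Since $i-b\le s$, principle (H$'$) gives $\|e_v\|_{(2)}\lesssim\|R_v\|_2$. At level $b$, we have $|q|\gtrsim2^{b-i}$ on the support of $\eta_i$, and hence $|(\rho,\sigma_v)|\gtrsim2^{b-i}$ by \eqref{eq:phase}. By Lemma \ref{lem:packets}(a), the difference has mean square norm $\lesssim2^{i-b}\mu_b$. If $i>J$, the same argument gives $\bbE\|\chi_s\eta_i[F_J]\|_2^2\lesssim2^{i-J}\|X\|_2^2$.

Put $a_i^2=\bbE\|\eta_i[F_i]\|_2^2$ for $i\le J$ and $a_i=0$ for $i>J$. By the triangle inequality,
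\[
2^{-s/2}h_{j,s}\lesssim a_{j+s}+\sum_{j\le b\le J}2^{(j-b)/2}\mu_b^{1/2}+2^{(j-J)/2}\|X\|_2 .
\]
By Lemma \ref{lem:levels} and \eqref{eq:summu}, the right side has $\ell^2$-norm $\lesssim\|X\|_2$ as a function of $j$. Hence \eqref{eq:Ej} and the Cauchy--Schwarz inequality yield
\[
\sum_j\cE_j\lesssim S\|X\|_2^2+\|X\|_2(\cF^*)^{1/2}.
\]
Insert this in \eqref{eq:sum}, and absorb the term containing $\cF^*$, which is finite, in the left side.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:wave}]
By homogeneity, we may assume that $\|X\|_\infty=M:=(\log2N)^{1/2}$. Let $1\le J\le N$, and truncate $X$ once at level $J$. In the notation of Lemma \ref{lem:step}, the first estimate of \eqref{eq:Es} and \eqref{eq:mass} give
\[
\cE\lesssim M^2\|X\|_2^2+M\|X\|_2\big(\cF_J(F)+\cF_J(F')\big)^{1/2}.
\]
Hence \eqref{eq:step} implies
\[
\big(\bbE\|F\|_3^3-\bbE\|F'\|_3^3\big)_++\cF_J(F')\lesssim\cF_J(F)+M^2\|X\|_2^2 .
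\]
Lemma \ref{lem:bounded} applies to $X'$, so $\bbE\|U_{T_J}X\|_3^3\lesssim\cF_J(U_{T_J}X)+M^2\|X\|_2^2$. By Lemma \ref{lem:initial}, the average over $J$ is $\lesssim M^2\|X\|_2^2=M\|X\|_\infty\|X\|_2^2$.
\end{proof}

\section{Main results}\label{sec:main}
We now pass from the adjoint group to all its covering groups.

\begin{thm}\label{thm:main}
Let $G$ be a connected Lie group locally isomorphic to $\Sp(2,\bbR)$, for example $\widetilde{\Sp}(2,\bbR)$. For $\frac32<p<3$, the group $G$ and all its lattices have the $\apschur$.
\end{thm}
\begin{proof}
By Section \ref{subsec:ap}, it suffices to treat $G$ and $2<p<3$. Let $Z$ be the center of $G$, and let $\pi:G\to G/Z\cong G_0$ be the quotient map. Choose $f\in C_c^\infty(G)$ with $\sum_{z\in Z}f(gz^{-1})=1$ for all $g$. Let $(A_m)$ be a F{\o}lner sequence in the discrete abelian group $Z$, and put
\[
b_m(z)=\frac{|A_m\cap zA_m|}{|A_m|},\qquad\chi_m(g)=\sum_{z\in Z}f(gz^{-1})\,b_m(z).
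\]
Then $\chi_m\in C_c(G)$, and $\chi_m\to1$ uniformly on compacta. Let $L\subset G$ be compact. For $g_1,g_2\in L$ and $z_1,z_2\in Z$,
\[
\check\chi_m(g_1z_1,g_2z_2)=b_m(z_1^{-1}z_2)+\sum_zf(g_1^{-1}g_2z^{-1})\big(b_m(zz_1^{-1}z_2)-b_m(z_1^{-1}z_2)\big),
\]
where $z$ runs over a finite set depending only on $L$. The function $b_m$ is positive definite with $b_m(1)=1$, and $b_m(z\,\cdot)-b_m\to0$ in $A(Z)$. Hence the restriction of $\check\chi_m$ to $LZ\times LZ$ has $M^\infty$-norm at most $2$ for large $m$.

Let $\varphi$ be one of the functions of Theorem \ref{thm:adjoint}, and choose $R$ such that $\check\varphi$ is supported in $\Theta_R$. For a suitable compact set $L$, the preimage of each rectangle of Lemma \ref{lem:loc} can be moved into $LZ\times LZ$ by a left translation. So for large $m$, the function $\psi=(\varphi\circ\pi)\chi_m\in C_c(G)$ satisfies $\|\check\psi\|_{M^p}\le2C_0\|\check\varphi\|_{M^p}$. Letting first $m\to\infty$ and then $\varphi\to1$ gives the required net.
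\end{proof}

\begin{rmk}
The exponent $3$ enters through \eqref{eq:three}: the derivative of $\|F\|_3^3$ is quadratic in $F$, and can therefore be compared with a square function. Our argument does not decide the exponents $3\le p\le4$. It also does not decide whether $L^p(L(\Gamma))$ has the operator space approximation property for a lattice $\Gamma$ in $G$ and $2<p<3$. It shows that the obstruction used in \cite{LdlS}, \cite{dL} and \cite{HdL2} is absent in this range.
\end{rmk}

\end{document}
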